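\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title[Periodic orbit quantization]{Periodic orbit quantization\\ for obstacle scattering in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Dirichlet Laplacian outside finitely many strictly convex analytic obstacles in the plane which satisfy the no-eclipse condition. We show that if the trapped set of the billiard map has dimension $2\delta<2/3$, then the high frequency scattering resonances are given, individually and with multiplicities, by the zeros of a finite sum over periodic billiard trajectories. At frequency $r$ this sum is the cycle expansion of the semiclassical zeta function, truncated at $r^{\delta+\eps}$ reflections and with as many higher order corrections. The error is $O(\exp(-r^c))$. As an application we recover resonant states from residues of weighted zeta functions. In particular, our results apply to the standard three-disc system.
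\end{abstract}

\maketitle

\section{Introduction}

On a convex co-compact hyperbolic surface the closed geodesics determine every resonance: up to a topological contribution, the resonances are the zeros of the Selberg zeta function \cite{PP01}. No such identity is available for scattering by convex obstacles. Since the work of Gaspard--Rice \cite{GR89} and Cvitanovi\'c--Eckhardt \cite{CE89}, physicists have nevertheless computed the resonances of this model from its periodic trajectories, with the semiclassical zeta function in place of Selberg's; see \cite{Wir99} for a review.

The classical half of this picture is now understood. Delarue, Sch\"utte and Weich \cite{DSW24} continued the resolvent and the weighted zeta functions of the billiard flow meromorphically, with the study of quantum resonances as one motivation. Building on their smooth models, Chaubet and Petkov \cite{CP22} continued the semiclassical zeta function. Whether periodic trajectories actually locate the quantum resonances has remained open; the lack of a rigorous justification is pointed out in the introduction of \cite{NSZ14}. In this article we show that they do if the trapped set is thin enough and sufficiently many corrections are included.

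We first state a simplified version of the main result. Let $\Omega_1,\dots,\Omega_J\subset\R^2$ be disjoint compact convex sets whose boundaries are real analytic with positive curvature, and put $\Omega=\bigcup\Omega_j$. We assume the \emph{no-eclipse condition}: no obstacle meets the convex hull of two others. The \emph{resonances} are the poles of the continuation of $(-\Delta-\lambda^2)^{-1}$, with Dirichlet condition on $\partial\Omega$, from $\im\lambda>0$ to the half plane $\re\lambda>0$. They are always counted with multiplicity. We write $2\delta$ for the Hausdorff dimension of the trapped set of the billiard map.

A \emph{closed word} $w=(w_1,\dots,w_n)$ is a sequence in $\{1,\dots,J\}$ whose cyclically consecutive letters are distinct. It is the itinerary of exactly one periodic trajectory, with length $T_w$ and linearized Poincar\'e map $\mathcal P_w$. Put
\begin{equation}\label{eq:tn}
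t_n^m(\lambda):=(-1)^n\sum_{|w|=n}\frac{e^{i\lambda T_w}}{|\det(\id-\mathcal P_w)|^{1/2}}\sum_{j=0}^m a_j(w)\lambda^{-j}.
\end{equation}
Here $a_0=1$, and the $a_j(w)$ are the corrections to Gutzwiller's formula, known in physics as the $\hbar$-expansion \cite{GA93}. They are stationary phase coefficients, computed from the trajectory and finitely many derivatives of $\partial\Omega$ at its reflection points; see Section~\ref{sec:traces}. The \emph{cycle expansion} is
\begin{equation}\label{eq:Z}
Z_{N,m}(\lambda):=\sum_{n=0}^NQ_n(\lambda),\qquad\text{where}\quad \sum_{n\ge0}Q_nz^n=\exp\Big(-\sum_{n\ge2}\frac{z^n}{n}\,t_n^m\Big)
\end{equation}
as formal power series. It involves only trajectories with at most $N$ reflections. For $m=0$ and $z=1$ the exponential is the semiclassical zeta function.

\begin{theorem}\label{thm:intro}
Suppose that $\delta<b<1/3$, fix $\alpha\ge1$ and $0<c<b-\delta$, and put $N=\lceil r^b\rceil$. For all large $r$ there are disjoint open sets of diameter at most $\exp(-r^c)$ with the following properties. Each of them contains as many resonances as zeros of $Z_{N,N}$. Together they contain all resonances and all zeros of $Z_{N,N}$ in
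\[
\{r\le\re\lambda\le2r,\ |\im\lambda|\le\alpha\}.
\]
\end{theorem}

For $J\ge3$ and large $\alpha$ the strip $|\im\lambda|\le\alpha$ contains infinitely many resonances \cite{CP22}. For three discs of radius $a$ with centers at mutual distance $R$, the hypothesis $\delta<1/3$ holds whenever $R/a>81/16$ (Remark~\ref{rem:discs}). This includes the standard value $R/a=6$. The general Theorem~\ref{thm:main} allows the depth $\alpha$ to grow up to $r^{(1/3-\delta)/2-\eps}$. Theorem~\ref{thm:states} gives a periodic orbit formula for resonant states, of the kind proposed in \cite{EFMW92} and discussed in \cite{BSW22}.

We stress that the number of corrections grows with the frequency. We do not prove that the uncorrected zeta function, or any fixed number of corrections, locates the resonances, and we do not treat $\delta\ge1/3$. The exponent $1/3$ comes from the waves creeping around the obstacles \cite{VWR94}. They have size $\exp(-cr^{1/3})$, are absent from \eqref{eq:tn}, and compete with a determinant of size up to $\exp(r^{\delta+\eps})$.

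For two obstacles there is one primitive periodic trajectory, and the resonances were described by Ikawa \cite{Ika83}, G\'erard \cite{Ger88} and Iantchenko \cite{Ian07}. For three or more, the known results concern resonance-free strips \cite{Ika88,PS10,Vac24}, upper bounds on the counting function \cite{NSZ14}, and the existence of infinitely many resonances \cite{CP22}. None of them locates individual resonances. For chaotic quantum maps, Faure \cite{Fau07} proved a trace formula up to any multiple of $\log r$; here times of order $r^{\delta+\eps}$ are needed.

The proof compares \eqref{eq:Z} with the determinant of the multiple scattering operator, as proposed by Wirzba \cite{Wir99}, who also identified the obstruction: the semiclassical limit need not commute with the expansion of the determinant. Truncation at the Heisenberg time, here $r^\delta$, goes back to Berry--Keating \cite{BK90}. We show that the multiple scattering kernel has a holomorphic amplitude in a strip of width $r^{-2/3}$, even across shadow boundaries (Section~\ref{sec:kernel}). This uses the complex scaling up to the boundary of \cite{HL94,SZ95} and is a form of the Gevrey~3 regularity in \cite{BLR87}. A single contour deformation (Section~\ref{sec:contours}) then evaluates the traces up to times almost $r^{1/3}$. It also shows that the expansion of the determinant has converged by time $r^{\delta+\eps}$, through a count of words in the spirit of \cite{GLZ04} (Section~\ref{sec:det}). Technical proofs are collected in Appendix~\ref{app}.

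\section{Geometric setup}

\subsection{The trapped set and its dimension}

A \emph{word} is a sequence in $\{1,\dots,J\}$ with consecutive letters distinct. We use the following standard facts \cite{Ika88,Mor91}. Every bi-infinite word $\omega$ is the itinerary of exactly one billiard trajectory $(x_t(\omega))_{t\in\mathbb Z}$, which depends continuously on $\omega$. These \emph{trapped trajectories} are non-grazing and form a hyperbolic set.

For a finite word $v$ let $E(v)$ be the unstable Jacobian of the billiard map along a trapped trajectory realizing $v$. It is well defined up to a bounded factor. By Bowen's formula, $\delta$ is the exponent for which there is a Gibbs measure giving the cylinder of $v$ a mass comparable to $E(v)^{-\delta}$. Call $v$ \emph{$r$-minimal} if $E(v)\ge r$ and no proper final segment of $v$ has this property. Such words have length $O(\log r)$, satisfy $E(v)\le Cr$, and define disjoint cylinders. Hence
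\begin{equation}\label{eq:count}
\#\{r\text{-minimal words}\}=O(r^\delta).
\end{equation}

\begin{remark}\label{rem:discs}
Let $d_0$ be the least distance between two obstacles and $\kappa_0$ the least curvature. Linearized flights and reflections are given, up to sign, by the matrices $\left(\begin{smallmatrix}1&d\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\k&1\end{smallmatrix}\right)$ with $d\ge d_0$ and $k\ge2\kappa_0$. By monotonicity $E(v)\ge c\mu^{|v|}$, where $\mu>1$ solves $\mu+\mu^{-1}=2+2d_0\kappa_0$. Thus $\delta\le\log(J-1)/\log\mu$. For three discs $d_0\kappa_0=R/a-2$, and $\mu>8$ if $R/a>81/16$.
\end{remark}

\subsection{The length functional}

We identify boundary points with their arclength coordinates. For $x,y$ on different obstacles put $\ell(x,y)=|x-y|$. Let $c(x,y)$ be the cosine of the angle between $y-x$ and the normal $\nu(x)$ pointing out of the obstacle. For points $x_t\in\partial\Omega_{w_t}$ along a finite or closed word put
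\[
\cL:=\sum_t\ell(x_t,x_{t-1}),\qquad \partial_t\cL:=\partial\cL/\partial x_t .
\]
The equation $\partial_t\cL=0$ says that the unit vectors from $x_t$ to $x_{t\pm1}$ have opposite tangential components. By the no-eclipse condition the vectors themselves are never opposite. So there is $c_0>0$ such that
\begin{equation}\label{eq:c0}
\partial_t\cL=0\quad\Longrightarrow\quad c(x_t,x_{t-1})=c(x_t,x_{t+1}),\quad |c(x_t,x_{t+1})|\ge2c_0 .
\end{equation}

\begin{lem}\label{lem:shadow}
For every $\rho>0$ there are $\eps_1>0$ and $n_1$ with the following property. If $x_t\in\partial\Omega_{\omega_t}$ for $|t|\le n_1$, and
\begin{equation}\label{eq:pseudo}
|\partial_t\cL|\le\eps_1,\qquad c(x_t,x_{t+1})\ge-c_0
\end{equation}
for $|t|<n_1$, then $|x_0-x_0(\omega)|\le\rho$.
\end{lem}

\begin{proof}
Otherwise a limit of counterexamples is a bi-infinite configuration satisfying \eqref{eq:pseudo} with $\eps_1=0$ and differing from the trapped trajectory with its itinerary. By \eqref{eq:c0} and the no-eclipse condition it is a billiard trajectory, which contradicts uniqueness.
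\end{proof}

Given $n_1$, attach to each word of length $2n_1+1$ a trapped trajectory realizing it. If the position $t$ is at distance at least $n_1$ from the ends of a word $w$, let $\bar x_t$ be the central reflection point of the trajectory attached to $(w_{t-n_1},\dots,w_{t+n_1})$, and $\bar c_t$ the cosine of its angle of reflection. We use the coordinate $z_t=\bar c_t(x_t-\bar x_t)$. It depends only on these $2n_1+1$ letters.

\begin{lem}\label{lem:local}
There is $\theta\in(1/2,1)$ such that for all small $\rho$, and then all large $n_1$, the following holds for every segment $v=(w_a,\dots,w_b)$ of such positions.
\begin{enumerate}
\item[i)] On the complex polydisc $|z|_\infty\le8\rho$ the function $\cL$ is holomorphic. Its Hessian in the interior variables is tridiagonal and differs entrywise by $O(\rho)$ from a uniformly positive real matrix. The same holds near a periodic trajectory, with a cyclically tridiagonal Hessian.
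\item[ii)] If $\rho\le\rho_*\le4\rho$ and $|z_a|,|z_b|\le\rho_*$, then $\cL$ has a unique critical point $z^*$ in the interior variables with $|z^*|_\infty\le\rho_*$. It satisfies $|z^*|_\infty\le\theta\rho_*$, is holomorphic in $(z_a,z_b)$, and is real for real endpoints. Moreover $|\nabla\cL(z)|_\infty\ge c|z-z^*|_\infty$ for $|z|_\infty\le4\rho$.
\item[iii)] The critical value $S_v(z_a,z_b)$ satisfies $|\partial_{z_a}\partial_{z_b}S_v|\le C/E(v)$ for $|z_a|,|z_b|\le4\rho$.
\end{enumerate}
\end{lem}

The proof is given in Appendix~\ref{app:local}.

\subsection{Reduction to the boundary}

Fix $\eps>0$. From now on $r$ is large, $1\le\alpha\le r^{1/3-\eps}$, and
\[
\lambda\in\cR:=\{r/2\le\re\lambda\le3r,\ |\im\lambda|\le C_0\alpha\},
\]
where the constant $C_0$ is chosen in Section~\ref{sec:zeros}. The constants $c,C$ do not depend on $r$, $\alpha$, $\lambda$ or the word under consideration.

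Let $H_j(\lambda)$ be the outgoing Poisson operator of the single obstacle $\Omega_j$ and $\Lambda_j=\partial_\nu H_j$ its Dirichlet-to-Neumann map. They are holomorphic in $\cR$ by Appendix~\ref{app:scaling}. Write $\Lambda=\bigoplus\Lambda_j$. On $L^2(\partial\Omega)$ define operators $M$ and $W$ with vanishing diagonal blocks by
\[
M_{ij}g:=-H_jg|_{\partial\Omega_i},\qquad W_{ij}g:=\partial_\nu H_jg|_{\partial\Omega_i}-\Lambda_i\big(H_jg|_{\partial\Omega_i}\big),\qquad i\ne j.
\]
Every outgoing solution outside $\Omega$ is uniquely a sum $\sum H_jg_j$, and its boundary value is $(\id-M)g$. Consequently the resonances in $\cR$ are the zeros of $\det(\id-M)$, with multiplicities; see \cite[Section~6]{NSZ14}. Taking normal derivatives shows that the Dirichlet-to-Neumann map $\mathcal N$ of the whole configuration satisfies
\begin{equation}\label{eq:N}
\mathcal N-\Lambda=W(\id-M)^{-1}.
\end{equation}
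To treat resonant states at the same time, fix a real analytic function $f$ on $\partial\Omega$ and put
\[
M_\beta:=M+\beta\lambda^{-1}fW,\qquad D(\lambda,\beta):=\det(\id-M_\beta),\qquad|\beta|\le1 .
\]
For Theorem~\ref{thm:intro} only $\beta=0$ is needed.

\section{The multiple scattering kernel}\label{sec:kernel}

Put $A:=\alpha+\log r$. A quantity is \emph{negligible} if it is $O(\exp(-cr^{1/3}))$. The \emph{thin strip} over a boundary component is $\{|\im s|\le cr^{-2/3}\}$, where $c>0$ may be decreased finitely many times. A function is \emph{tame} if it is holomorphic and $O(e^{CA})$ on a thin strip, or on a product of thin strips.

A \emph{symbol} near a real point is a sequence $(p_j)_{j\ge0}$ of functions, holomorphic on a complex neighborhood independent of $r$, with $|p_j|\le C^{j+1}j^{2j}$. We put
\[
p^\sharp(\,\cdot\,;h):=\sum_{j\le r^{1/3}}p_jh^j ,
\]
which is uniformly bounded for $|h|\le cr^{-2/3}$. A tame function $p$ \emph{has the symbol} $(p_j)$ near a point if $p-p^\sharp(\,\cdot\,;1/\lambda)$ is negligible on the part of the thin strip above a neighborhood of that point. The phrase \emph{negligible near a point} is understood in the same way.

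\begin{lem}\label{lem:DN}
Let $\varphi(s)=\ell(x,s)$, where $s\in\partial\Omega_j$ and $x$ lies in the thin strip over another component. Let $p$ be tame and put $p':=\lambda^{-1}e^{-i\lambda\varphi}\Lambda_j(e^{i\lambda\varphi}p)$.
\begin{enumerate}
\item[i)] The function $p'$ is tame.
\item[ii)] If $p$ is negligible near $s_0$, then so is $p'$.
\item[iii)] If $c(s_0,\re x)\ne0$ and $p$ has a symbol near $s_0$, then so has $p'$. It is obtained from the normal derivative of the formal outgoing WKB solution with boundary value $e^{i\lambda\varphi}\sum p_j\lambda^{-j}$. For real arguments $p'_0=i|c(s,x)|p_0$.
\end{enumerate}
These statements are locally uniform and holomorphic in $x$ and in further parameters.
\end{lem}

The proof is given in Appendix~\ref{app:DN}. Note that i) holds across the shadow boundary.

\begin{prop}\label{prop:kernel}
For $x,y$ on different obstacles the kernel of $M_\beta$ is $\lambda^{1/2}e^{i\lambda\ell(x,y)}b(x,y)$, where $b$ is tame in both variables. The function $b$ is negligible near every real pair with $c(y,x)<0$. Near every real pair with $c(x,y)>0$ and $c(y,x)>0$ it has a symbol, with
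\begin{equation}\label{eq:b0}
b_0=-e^{-i\pi/4}(2\pi\ell(x,y))^{-1/2}\,c(y,x)\,\big(1+2i\beta f(x)c(x,y)\big).
\end{equation}
\end{prop}

\begin{proof}
Let $G(x,y)=\frac i4H_0^{(1)}(\lambda|x-y|)$. By Green's formula and the symmetry of $\Lambda_j$, the kernel of $H_j$ is
\[
K(x,\cdot)=(\partial_\nu-\Lambda_j)G(x,\cdot).
\]
By Hankel's expansion, $\lambda^{1/2}e^{-i\lambda|x-y|}G$ has a symbol away from $x=y$, with leading term $e^{i\pi/4}(8\pi|x-y|)^{-1/2}$. Lemma~\ref{lem:DN}~i) shows that $\lambda^{-1/2}e^{-i\lambda\ell}K$ is tame.

The normal derivative of $|x-y|$ at $y$ is $-c(y,x)$. If $c(y,x)<0$, the expansion of $G(x,\cdot)$ is therefore itself the outgoing WKB solution. The symbols of $\partial_\nu G$ and $\Lambda_jG$ then coincide, and $K$ is negligible. If $c(y,x)>0$, their leading terms are opposite, and $K=-2i\lambda c(y,x)G$ to leading order. This proves the proposition for $\beta=0$.

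The same argument applies with $\partial_{\nu(x)}G$ in place of $G$. The kernel of $W$ is $(\partial_\nu-\Lambda_i)K(\cdot,y)$, so it remains to apply the three parts of Lemma~\ref{lem:DN} in the variable $x$. Where both cosines are positive, the leading term is $-2i\lambda c(x,y)K$.
\end{proof}

\section{Deformation of contours}\label{sec:contours}

Consider a word with $n$ steps which is either closed or has fixed real endpoints $x_0,x_n$. Throughout we assume
\begin{equation}\label{eq:An}
An\le r^{1/3-\eps/2},
\end{equation}
so that a negligible quantity multiplied by $e^{CAn}$ is still negligible. Let $X$ be the real torus of the free variables. For $F$ holomorphic and $O(C^n)$ on the product of the thin strips, put
\[
I(F):=\int_X F(x)\,e^{i\lambda\cL(x)}\prod_t\lambda^{1/2}b(x_t,x_{t-1})\,dx .
\]
Let $\eta=cr^{-2/3}$ with $c$ small, and let $\Theta$ be the pullback of the integrand, as a differential form, under
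\[
x\longmapsto x+i\eta\nabla\cL(x).
\]

\begin{lem}\label{lem:global}
One has $I(F)=\int_X\Theta$, and the density of $\Theta$ is $O(e^{CAn}\exp(-cr^{1/3}|\nabla\cL|^2))$. For fixed $\eps_1>0$ this density is negligible wherever \eqref{eq:pseudo} fails for some free variable $x_t$.
\end{lem}

\begin{proof}
Since $|\partial_t\cL|\le2$, the deformation stays in the thin strips, and the identity follows from Stokes' theorem. The Jacobian is $O(C^n)$ because each row has at most three nonzero entries. Each term of $\cL$ is real analytic in two variables. Hence, for real $v$ with small entries,
\begin{equation}\label{eq:ImL}
\im\cL(x+iv)=v\cdot\nabla\cL(x)+O\Big(\sum_t|v_t|^3\Big).
\end{equation}
For $v=\eta\nabla\cL$ this is at least $\eta|\nabla\cL|^2/2$. Together with $|e^{i\lambda\cL}|\le e^{CAn}e^{-\re\lambda\,\im\cL}$ and the tameness of $b$, this gives the bound. It is negligible if some $|\partial_t\cL|\ge\eps_1$. If $c(x_t,x_{t+1})\le-c_0$, the factor $b(x_{t+1},x_t)$ is negligible by Proposition~\ref{prop:kernel}.
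\end{proof}

Now let $z^*$ be a real critical point as in Lemma~\ref{lem:local}~ii), or the periodic trajectory of a closed word. Let $Q=\{|z-z^*|_\infty\le\rho'\}$ with $0<\rho'\le\rho$ fixed. We take $\rho$ so small that the symbols of Proposition~\ref{prop:kernel} are defined on the polydiscs of Lemma~\ref{lem:local}.

\begin{lem}\label{lem:steep}
Suppose that $F-1$ is negligible above $Q$, and let $|\varpi-e^{i\pi/4}|\le1/10$. Then, up to a negligible error,
\[
\int_Q\Theta=\int_{z^*+\varpi(Q-z^*)}e^{i\lambda\cL}\prod_t\lambda^{1/2}b^\sharp(x_t,x_{t-1};1/\lambda)\,dx .
\]
\end{lem}

\begin{proof}
First replace $F$ by $1$ and each $b$ by $b^\sharp$, at a negligible cost. The new integrand is holomorphic on a polydisc independent of $r$.

Write $u=z-z^*$. Move the imaginary displacement linearly from $\eta\nabla\cL$ to $\eta u$. By \eqref{eq:ImL} and the positivity of the Hessian, $\im\cL\ge c\eta|u|^2$ during this homotopy. Next move through the contours $z^*+\varpi'u$, with $\varpi'$ on the segment from $1+i\eta$ to $\varpi$. If $\mathcal H$ is the Hessian at $z^*$, Taylor's formula gives
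\[
\im\cL(z^*+\varpi'u)=\re\varpi'\,\im\varpi'\;u\cdot\mathcal Hu+O\Big(\im\varpi'\sum_t|u_t|^3\Big)\ge c\eta|u|^2 .
\]
By Stokes' theorem the two integrals differ by integrals over the at most $2n$ faces of $Q$ times the homotopy interval. There $|u|\ge\rho'$ and the Jacobians are $O(C^n)$, so these terms are negligible.
\end{proof}

\section{Periodic orbit expansion of the determinant}\label{sec:det}

\subsection{Traces}\label{sec:traces}

Let $w$ be a closed word of length $n$ and $x^*$ its periodic trajectory. For $u\in\R^n$ and small $\zeta\in\C$ put $x=x^*+e^{i\pi/4}\zeta u$ and
\[
\Psi_w(u,\zeta):=e^{i\pi n/4}\exp\big(i\zeta^{-2}(\cL(x)-T_w)\big)\prod_tb^\sharp(x_t,x_{t-1};\zeta^2).
\]
The Taylor coefficient $\Psi_{w,k}(u)$ of $\zeta^k$ is a polynomial times the Gaussian $\exp(-u\cdot\mathcal Hu/2)$, where $\mathcal H$ is the Hessian of $\cL$ at $x^*$. It is odd in $u$ for odd $k$, and independent of $r$ for $k\le2r^{1/3}$. We define the corrections by
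\begin{equation}\label{eq:aj}
\int_{\R^n}\Psi_{w,2j}(u)\,du=(-1)^n|\det(\id-\mathcal P_w)|^{-1/2}\,a_j(w,\beta),
\end{equation}
and put $a_j(w)=a_j(w,0)$. Like the $b_j$, they depend on $\partial\Omega$ only through finitely many derivatives at the reflection points. Let $c_t$ be the cosine of the angle of reflection at $x^*_t$. Hill's formula \cite{BT10} reads $\det\mathcal H=|\det(\id-\mathcal P_w)|\prod_tc_t^2/\ell(x_t^*,x_{t-1}^*)$. With \eqref{eq:b0} it gives
\begin{equation}\label{eq:a0}
a_0(w,\beta)=\prod_t\big(1+2i\beta f(x^*_t)c_t\big).
\end{equation}
We define $t_n^m(\lambda,\beta)$ and $Z_{N,m}(\lambda,\beta)$ by \eqref{eq:tn} and \eqref{eq:Z}, using $a_j(w,\beta)$.

\begin{prop}\label{prop:trace}
If \eqref{eq:An} holds and $m\le r^{1/3}$, then
\begin{gather*}
|\tr M_\beta^n-t_n^m(\lambda,\beta)|\le e^{C\alpha n}(Cr^{-1/3})^m+Ce^{-cr^{1/3}},\\
|t_n^m(\lambda,\beta)|\le C_1^n\max_{|w|=n}|e^{i\lambda T_w}|,
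\end{gather*}
where $C_1$ does not depend on $C_0$.
\end{prop}

\begin{proof}
The trace is the sum of $I(1)$ over the at most $J^n$ closed words, so it suffices to treat one word. By Lemmas~\ref{lem:global} and~\ref{lem:shadow}, only a small cube $Q$ around $x^*$ contributes more than a negligible amount. Apply Lemma~\ref{lem:steep} with $\varpi=e^{i\pi/4}\zeta/|\zeta|$, where $\zeta=\lambda^{-1/2}$. Whenever $|\zeta||u|_\infty\le c$ and $|\zeta|\le cr^{-1/3}$, the terms of order three and higher in $\cL$ are dominated by the quadratic term, so that
\begin{equation}\label{eq:gauss}
|\Psi_w(u,\zeta)|\le C^ne^{-c|u|^2}.
\end{equation}
We may therefore restrict to $|u|_\infty\le U:=r^{1/3}$. Up to a negligible error we obtain
\[
I(1)=e^{i\lambda T_w}\Phi(\lambda^{-1/2}),\qquad\Phi(\zeta):=\int_{|u|_\infty\le U}\Psi_w(u,\zeta)\,du .
\]
The function $\Phi$ is even. By \eqref{eq:gauss} it is holomorphic and $O(C^n)$ for $|\zeta|\le cr^{-1/3}$. At $\zeta=\lambda^{-1/2}$ its Taylor polynomial of degree $2m$ is thus $O(C^n)$ and differs from $\Phi$ by at most $C^n(Cr^{-1/3})^m$.

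It remains to extend the integrals in the Taylor coefficients to $\R^n$. For $|u|_\infty>U$ apply Cauchy's estimate to \eqref{eq:gauss} on the circle $|\zeta|=c/|u|_\infty$. For $k\le2m\le2U$ this gives
\[
|\Psi_{w,k}(u)|\le C^n(C|u|_\infty)^ke^{-c|u|^2}\le C^ne^{-c|u|^2/2}.
\]
Hence the extension costs $C^n\exp(-cr^{2/3})$. Both estimates now follow from \eqref{eq:aj}.
\end{proof}

\subsection{Growth of the determinant}

The next estimate holds for every value of $\delta$.

\begin{prop}\label{prop:growth}
Put $\Xi:=\alpha^2r^\delta\log^3r$. For $\lambda\in\cR$, $|\beta|\le1$ and $|z|\le e^\alpha$ one has
\[
\log|\det(\id-zM_\beta)|\le C\Xi .
\]
\end{prop}

\begin{proof}
Let $L=\lceil C'\log r\rceil$, with $C'$ so large that every word of length $L/2$ has an $r$-minimal final segment. Then \eqref{eq:An} holds for $n=L$. We claim that for every integer $d\ge1$ the singular values satisfy
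\begin{equation}\label{eq:rank}
s_{R+1}(M_\beta^L)\le e^{CAL}2^{-d}+Ce^{-cr^{1/3}},\qquad R:=\lceil Cr^\delta\rceil d .
\end{equation}

\emph{Step 1: cutoffs.} Write $M_\beta^L=\sum_wM_w$, where $M_w$ is the product of blocks along the word $w=(w_0,\dots,w_L)$. Fix $\rho$ as in Lemma~\ref{lem:local}. Then choose $n_1$ and $\eps_1$ so that Lemma~\ref{lem:local} applies and so that, by Lemma~\ref{lem:shadow}, the conditions \eqref{eq:pseudo} force $|z_t|\le\rho/2$ for $n_1\le t\le L-n_1$.

For these $t$ let $\chi_t$ be the convolution of the indicator function of $\{|z_t|\le\rho\}$ with a periodized normalized Gaussian of width $r^{-1/3}$. It is holomorphic and bounded on the thin strip. Up to a negligible error it equals $1$ above compact subsets of $\{|z_t|<\rho\}$ and $0$ above compact subsets of $\{|z_t|>\rho\}$. By Lemma~\ref{lem:global}, $I(1-\prod\chi_t)$ is negligible for all real endpoints. Thus
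\[
M_w=M_w^{\mathrm{out}}K_wM_w^{\mathrm{in}}+\text{negligible}.
\]
Here the outer factors consist of $n_1$ blocks each, and $K_w$ is the product of the remaining blocks with all the $\chi_t$ inserted.

\emph{Step 2: the middle kernel.} Let $y$ and $x$ be the initial and final variables of $K_w$, in the coordinates $z$. The kernel is negligible unless $|x|,|y|\le\rho_*:=\theta^{-1/2}\rho$. In that case the critical point satisfies $|z^*|_\infty\le\theta^{1/2}\rho$. Let $Q$ be the cube around $z^*$ of radius $\rho'=(1-\theta^{1/2})\rho/2$.

Apply Lemma~\ref{lem:global} with $F$ the product of the interior cutoffs. Outside the box $|z|_\infty\le2\rho$ the function $F$ is negligible. Inside the box but outside $Q$ one has $|\nabla\cL|\ge c\rho'$, by Lemma~\ref{lem:local}~ii). Above $Q$ the function $F-1$ is negligible. Lemma~\ref{lem:steep} with $\varpi=e^{i\pi/4}$ gives, up to a negligible error,
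\[
K_w(x,y)=\chi_{L-n_1}(x)\,\chi_{n_1}(y)\,e^{i\lambda S(y,x)}B_w(x,y).
\]
Here $S$ is the critical value, and $B_w$ is the integral of $e^{i\lambda(\cL-S)}\prod\lambda^{1/2}b^\sharp$ over the contour $z^*+e^{i\pi/4}u$, $|u|_\infty\le\rho'$.

This integral makes sense for complex $|x|\le4\rho$, since $z^*$ is holomorphic in $x$. By Lemma~\ref{lem:local}~i) we still have $\im(\cL-S)\ge0$ on the contour. So $B_w$ is holomorphic in $|x|\le4\rho$ and $O(e^{CAL})$.

\emph{Step 3: forgetting the remote past.} Let $v$ be the $r$-minimal final segment of $(w_{n_1},\dots,w_{L-n_1})$. Then $\partial_xS(y,x)=\partial_xS_v(y',x)$, where $y'$ is the entry of $z^*$ at the beginning of $v$. By Lemma~\ref{lem:local}~iii),
\[
|\partial_xS(y,x)-\partial_xS_v(0,x)|\le C/r,\qquad|x|\le4\rho .
\]
The difference $S(y,0)-S_v(0,0)$ is real and $O(L)$. Hence $e^{i\lambda(S(y,x)-S_v(0,x))}B_w(x,y)$ is holomorphic and $O(e^{CAL})$ in $|x|\le4\rho$. On $|x|\le\rho_*\le2\rho$ we replace it by its Taylor polynomial of degree $d-1$. Up to an error $e^{CAL}2^{-d}$ and a negligible one, the range of $M_w$ then lies in the span of
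\[
M_w^{\mathrm{out}}\big(\mathbf 1_{|x|\le\rho_*}\,\chi_{L-n_1}\,e^{i\lambda S_v(0,x)}x^j\big),\qquad0\le j<d .
\]
This space depends only on $v$ and on the $n_1$ letters on either side of it. By \eqref{eq:count} there are $O(r^\delta)$ such spaces. Summing over the at most $J^{L+1}$ words proves \eqref{eq:rank}.

\emph{Step 4: eigenvalues.} Let $\mu_1,\mu_2,\dots$ be the eigenvalues of $M_\beta$, ordered by decreasing modulus. We have $\|M_\beta\|\le e^{C_2A}$. Choose $d=O(AL)$ so that \eqref{eq:rank} gives $s_{R+1}(M_\beta^L)\le e^{-(C_2+20)AL}$. Weyl's inequality yields
\[
|\mu_{2R}|^{2RL}\le\prod_{j\le2R}s_j(M_\beta^L)\le e^{-20ALR},
\]
so $|\mu_j|\le e^{-10A}$ for $j\ge2R$.

The kernel of $M_\beta$ is holomorphic and $O(\exp(Cr^{1/3}))$ on the thin strips. Truncating its Fourier series gives $s_j(M_\beta)\le\exp(Cr^{1/3}-cjr^{-2/3})$, and by Weyl's inequality $|\mu_j|$ obeys a bound of the same form. We use this bound for $j>r^2$. Altogether
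\[
\sum_j\log(1+e^\alpha|\mu_j|)\le CRA+r^2e^{-9A}+1\le C\Xi .\qedhere
\]
\end{proof}

\subsection{Resonances as zeros of the cycle expansion}\label{sec:zeros}

Assume now that $\delta<1/3$, and let the integers $N,m$ and the depth $\alpha\ge1$ satisfy
\begin{equation}\label{eq:range}
\alpha r^{\delta+\eps}\le N\le\frac{r^{1/3-\eps}}{\alpha},\qquad\frac{\alpha N}{\sqrt{\log r}}\le m\le r^{1/3}.
\end{equation}
Put
\[
\mathcal B:=\{r\le\re\lambda\le2r,\ |\im\lambda|\le\alpha\},\qquad\varrho:=\exp\Big(-\frac N{\alpha r^{\delta+\eps/2}}\Big)\le\exp(-r^{\eps/2}).
\]
Let $\mathcal U$ be the union of the open discs of radius $\varrho$ around the resonances in $\cR$.

\begin{theorem}\label{thm:main}
For $r$ large, depending only on $\Omega$, $\eps$ and $f$, the following holds.
\begin{enumerate}
\item[i)] One has $|D(\lambda,\beta)-Z_{N,m}(\lambda,\beta)|\le e^{-\alpha N/2}$ for $\lambda\in\cR$ and $|\beta|\le1$.
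\item[ii)] All zeros of $Z_{N,m}(\cdot,0)$ in $\mathcal B$ lie in $\mathcal U$. Every connected component of $\mathcal U$ which meets $\mathcal B$ has diameter at most $r\varrho$ and contains as many resonances as zeros of $Z_{N,m}(\cdot,0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
i) Write $\det(\id-zM_\beta)=\sum q_nz^n$. By \eqref{eq:range} we have $\Xi=o(\alpha N)$. Proposition~\ref{prop:growth} and Cauchy's estimate on $|z|=e^\alpha$ give
\[
\sum_{n>N}|q_n|\le e^{C\Xi-\alpha N}\le e^{-3\alpha N/4}.
\]
For $n\le N$, the numbers $q_n$ and $Q_n$ are the Taylor coefficients of $\exp(-\sum_{k\le N}z^kt_k/k)$ with $t_k=\tr M_\beta^k$ and $t_k=t_k^m$, respectively; in both cases $t_1=0$. Proposition~\ref{prop:trace} applies to all $k\le N$. It shows that both sequences are bounded by $e^{C_3\alpha k}$ and that they differ by at most
\[
\eps_*:=\exp\big(-\tfrac15\alpha N\sqrt{\log r}\big)+Ce^{-cr^{1/3}} .
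\]
On the circle $|z|=e^{-C_3\alpha}/2$ the two exponentials therefore differ by at most $3\eps_*$. By Cauchy's estimate, $\sum_{n\le N}|q_n-Q_n|\le e^{C\alpha N}\eps_*$. This is at most $e^{-\alpha N}$, because $\alpha N\le r^{1/3-\eps}$.

ii) We suppress $\beta=0$. Choose $\sigma_0$ with $C_1e^{-d_0\sigma_0}\le1/100$, and put $C_0=9\sigma_0+16$. On the line $\im\lambda=\sigma_0$ we have $|t_n^m|\le100^{-n}$. Cauchy's estimate on $|z|=2$ gives $|Z_{N,m}-1|\le1/4$ there, so $|D|\ge1/2$ by i).

Consider the discs of radius $R_0=8(\sigma_0+2\alpha)$ centered on this line, with real parts in $[r-1,2r+1]$. They lie in $\cR$, where $\log|D|\le C\Xi$. By Jensen's formula the concentric discs of radius $R_0/2$ contain $O(\Xi)$ resonances. Dividing by the corresponding Blaschke factors and applying Harnack's inequality gives
\begin{equation}\label{eq:lower}
\log|D(\lambda)|\ge-C\Xi\log(R_0/\varrho)=-o(\alpha N)
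\end{equation}
for all $\lambda\notin\mathcal U$ within distance $1$ of $\mathcal B$. The same count shows that the components of $\mathcal U$ meeting $\mathcal B$ have diameter $O(\Xi\varrho)$, which is less than $r\varrho$. By i) and \eqref{eq:lower}, $|D-Z_{N,m}|<|D|$ on $\mathcal B\setminus\mathcal U$ and on the boundaries of these components. Rouch\'e's theorem finishes the proof.
\end{proof}

Theorem~\ref{thm:intro} is the special case in which $\alpha$ is fixed, $m=N$, and $\eps$ is small.

\subsection{Application: weighted zeta functions and resonant states}

Define the weighted zeta function
\[
Z^f_{N,m}(\lambda):=\lambda\,\frac{\partial_\beta Z_{N,m}(\lambda,0)}{Z_{N,m}(\lambda,0)} .
\]
By \eqref{eq:a0}, it is a truncated and corrected version of the series
\[
-2i\lambda\sum_{n\ge2}\frac{(-1)^n}{n}\sum_{|w|=n}\frac{e^{i\lambda T_w}}{|\det(\id-\mathcal P_w)|^{1/2}}\sum_tf(x^*_t)c_t .
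\]
This is a semiclassical counterpart of the weighted zeta function of \cite{DSW24}. At a simple resonance $\lambda_0$ we normalize the resonant state $u$ by requiring that the resolvent kernel minus $u(x)u(y)/(\lambda_0^2-\lambda^2)$ be holomorphic near $\lambda_0$.

\begin{theorem}\label{thm:states}
In the setting of Theorem~\ref{thm:main}, let $V$ be a component of $\mathcal U$ which meets $\mathcal B$. Then
\[
\frac1{2\pi i}\oint_{\partial V}\tr\big(f(\mathcal N-\Lambda)\big)\,d\lambda=-\frac1{2\pi i}\oint_{\partial V}Z^f_{N,m}\,d\lambda+O(e^{-\alpha N/4}).
\]
In particular, if $V$ contains a single simple resonance $\lambda_0$, and $\lambda_0'$ is the zero of $Z_{N,m}(\cdot,0)$ in $V$, then
\[
\int_{\partial\Omega}f\,(\partial_\nu u)^2\,ds=2\lambda_0\Res_{\lambda=\lambda_0'}Z^f_{N,m}(\lambda)+O(e^{-\alpha N/5}).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:N}, $\tr(f(\mathcal N-\Lambda))=-\lambda\,\partial_\beta D/D$ at $\beta=0$. Cauchy's estimate in $\beta$ gives $|\partial_\beta D|\le e^{C\Xi}$ and $|\partial_\beta(D-Z_{N,m})|\le e^{-\alpha N/2}$. Together with \eqref{eq:lower} this shows that the two logarithmic derivatives differ by at most $e^{-\alpha N/3}$ on $\partial V$, which proves the first formula. The singular part of $\mathcal N$ is obtained from that of the resolvent kernel by taking normal derivatives in both variables. It equals $\partial_\nu u\otimes\partial_\nu u/(\lambda_0^2-\lambda^2)$, and the second formula follows.
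\end{proof}

\appendix
\section{Technical proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:local}}\label{app:local}

Consider a trapped trajectory with flight lengths $d_t$, curvatures $\kappa_t$ and cosines $c_t$. In the coordinates given by $c_t$ times arclength, the Hessian of $\cL$ has the entries
\[
\mathcal H_{tt}=\frac1{d_t}+\frac1{d_{t+1}}+\frac{2\kappa_t}{c_t},\qquad|\mathcal H_{t-1,t}|=\frac1{d_t}.
\]
It is uniformly strictly diagonally dominant, and i) follows by continuity. For a suitable $\theta<1$, the map $z_t\mapsto z_t-\partial_t\cL/\mathcal H_{tt}$ has Lipschitz constant at most $\theta^2$ in the supremum norm, endpoints included. It moves the origin by $o(1)$ as $n_1\to\infty$. The contraction principle gives ii).

This map couples only neighboring positions. So $z^*_t$ differs from a trapped trajectory realizing $w$ by $O(\theta^{\min(t-a,b-t)})$. Eliminating the interior variables successively writes $\partial_{z_a}\partial_{z_b}S_v$ as a bounded factor times the product of the numbers $-\partial_t\partial_{t+1}\cL/\pi_t$, where
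\[
\pi_t=\partial_t^2\cL-(\partial_{t-1}\partial_t\cL)^2/\pi_{t-1}.
\]
This recursion is contracting by diagonal dominance. Hence the factors at $z^*$ differ from those along the trapped trajectory by amounts with a bounded sum. Along the trapped trajectory, the product is the reciprocal of the expansion of a wave front issued from a point, which is comparable to $E(v)$. This proves iii).\qed

\subsection{Complex scaling up to the boundary}\label{app:scaling}

Outside one obstacle use the global coordinates $(s,T)$ of arclength and distance. The metric is $(1+\kappa(s)T)^2ds^2+dT^2$. Substituting $T=at$ leads to the form
\[
q(u,v)=\iint_{t>0}\big(a^{-2}g\,\partial_tu\,\partial_t\bar v+g^{-1}\partial_su\,\partial_s\bar v-\lambda^2gu\bar v\big)\,ds\,dt,\qquad g=1+a\kappa t .
\]
For $|\arg a|\le\pi/3$ and $|a|$ near $1$ it is uniformly bounded for the norm
\[
\|u\|^2=\iint(1+t)\big(|\partial_tu|^2+r^2|u|^2\big)+(1+t)^{-1}|\partial_su|^2 .
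\]
Take $a=e^{i\pi/4}$. Then $\im g^{-1}\le0$, and so
\[
-\im q(u,u)\ge\iint c(1+t)|\partial_tu|^2+cr^2t|u|^2-Cr\alpha(1+t)|u|^2 .
\]
By rescaling $t$, we have $\int|\partial_tu|^2+r^2t|u|^2\,dt\ge cr^{4/3}\int|u|^2\,dt$. Since $\alpha=o(r^{1/3})$, this absorbs the negative term. The real part of $q$ controls $\partial_su$, because $\re g^{-1}\ge c/(1+t)$. Therefore
\begin{equation}\label{eq:coercive}
|q(u,u)|\ge cr^{-2/3}\|u\|^2 .
\end{equation}

By the Lax--Milgram lemma the scaled Dirichlet problem is uniquely solvable, holomorphically in $\lambda\in\cR$. Its weak normal derivative $\partial_\nu u=a^{-1}\partial_tu|_{t=0}$ is $\Lambda_j(u|_{t=0})$. Indeed, let $\im\lambda>0$ and $a=e^{i\vartheta}$ with $0\le\vartheta\le\pi/4$. The three coefficients of $q$ then have arguments in $[-\pi+2\arg\lambda,0]$, so $q$ is coercive for all $a$ near this arc. The normal derivative is holomorphic in $a$ and constant for real $a$, hence constant. Continuation in $\lambda$ identifies it with $\Lambda_j$ throughout $\cR$. Green's formula then shows that $H_j$ is holomorphic in $\cR$ as well.

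Now let $|\im\sigma|\le cr^{-2/3}$, and let $\psi(s)$ be smooth and real with $|\psi'|\le cr^{1/3}$. Replace $\kappa(s)$ by $\kappa(s+\sigma)$, and $(u,v)$ by $(e^{-\psi}u,e^\psi v)$. This changes the form by at most $Ccr^{-2/3}\|u\|\|v\|$, so \eqref{eq:coercive} persists if $c$ is small. Hence the solution of the shifted problem with boundary value $h$ and source $F$ supported in $t\le1$ satisfies
\begin{equation}\label{eq:agmon}
\|e^\psi\partial_\nu u\|_{H^{-1/2}}\le r^C\big(\|e^\psi h\|_{H^1}+\|e^\psi F\|_{L^2}\big).
\end{equation}
Finally, suppose that $h$ is holomorphic on the thin strip. For real $\sigma$, the shifted problem with boundary value $h(\cdot+\sigma)$ has normal derivative $(\Lambda_jh)(\cdot+\sigma)$. The problem depends holomorphically on $\sigma$, so $\Lambda_jh$ extends holomorphically to the thin strip and this identity persists.

\subsection{Proof of Lemma~\ref{lem:DN}}\label{app:DN}

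On the line $s+i\tau$ in the thin strip use the weight $\psi(s)=\re\lambda\cdot\im\varphi(s+i\tau)$. The imaginary parts of $x$ and $s+i\tau$ are at most $cr^{-2/3}$, so $|\psi'|\le Ccr^{1/3}$. The weight is thus admissible if the strips are thin enough. For $h=e^{i\lambda\varphi}p$ the right-hand side of \eqref{eq:agmon} is $O(e^{CA})$. This bounds $p'$ in $H^{-1/2}$ on each horizontal line. Since $p'$ is holomorphic, the mean value formula with a smooth radial kernel of radius $1/r$ turns this into a pointwise bound, at the cost of a power of $r$. This proves i).

For ii), add $c'r^{1/3}\psi_1$ to the weight. Here $0\le\psi_1\le1$ equals $1$ near $s_0$ and is supported where $p$ is negligible, and $c'$ is small. The right-hand side of \eqref{eq:agmon} is still $O(e^{CA})$, and we gain the factor $\exp(-c'r^{1/3})$ near $s_0$.

For iii), solve the eikonal equation holomorphically near $(s_0,0)$, with $\phi(s,0)=\varphi(s)$ and $\partial_T\phi(s,0)=(1-\varphi'(s)^2)^{1/2}$. Then solve the transport equations
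\[
2\nabla\phi\cdot\nabla P_j+(\Delta\phi)P_j=i\Delta P_{j-1},\qquad P_j|_{T=0}=p_j .
\]
Work on polydiscs in coordinates which straighten the rays. Then $P_j$ is a sum over $k\le j$ of terms obtained from $p_{j-k}$ by applying $\Delta$ and integrating along the rays $k$ times. Shrinking the polydisc by $O(1/k)$ at each step, Cauchy's estimates show that these $k$ operations cost a factor $(Ck)^{2k}$. So $(P_j)$ is a symbol. The function $u_0=e^{i\lambda\phi}P^\sharp(\,\cdot\,;1/\lambda)$ solves the Helmholtz equation up to $e^{i\lambda\phi}$ times a negligible function.

Evaluate $u_0$ at $(s+i\tau,at)$. Since $\re\partial_T\phi\ge c$, we have $|e^\psi u_0|\le e^{CA-crt}$ for small $t$. Multiply $u_0$ by fixed cutoffs $\chi(s)$ and $\chi_1(t)$, equal to $1$ near $s_0$ and $0$, and subtract the result from the exact solution of the shifted problem. After multiplication by $e^\psi$, the boundary value and the source of this difference are $O(e^{CA})$. They are negligible for $s$ near $s_0$. As in ii), it follows that $e^{-i\lambda\varphi}(\Lambda_jh-\partial_Tu_0|_{T=0})$ is negligible near $s_0$. This gives the symbol of $p'$, with leading term $i(1-\varphi'^2)^{1/2}p_0=i|c(s,x)|p_0$. Every step is holomorphic and locally uniform in the parameters.\qed

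\end{document}
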